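\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{-1,1\}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\medskip\noindent{\bf Remark}\hspace*{1em}}{\medskip}

\begin{document}
\title{Random Restrictions and\\ Polynomial Threshold Functions of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If all but a small random fraction of the variables of a halfspace are fixed at random, what remains is usually close to a constant. Kabanets, Kane and Lu extended this fact to polynomial threshold functions (PTFs) of degree $d$. Their bound loses a factor exponential in $d^2$, which confines its applications to degrees below $\sqrt{\log n/\log\log n}$.

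We show that the true dependence on the degree is polynomial, by proving the following restriction lemma:
\begin{quote}
Keep each variable of a degree $d$ PTF with probability $\beta$, and fix the others at random. Except with probability $O(d^{13}\sqrt{\beta\log(1/\delta)})$, the resulting function is $\delta$-close to a constant.
\end{quote}
The dependence on $\beta$ and $\delta$ is optimal.

It follows that the sensitivity of a degree $d$ PTF at a random point is at least $t$ with probability $O(d^{13}/\sqrt t)$, which is optimal in $t$. Hence its Boolean surface area is $O(d^{13}\log n)$, improving the bound $(\log n)^{O(d^2)}$ of Chang, Slote, Tseng, Volberg and Zhang. It also follows that constant-depth circuits with $n^{1+\epsilon}$ wires and PTF gates of degree $n^{\epsilon}$ cannot approximate parity.

The main step shows that the \emph{value} of a low-degree polynomial, and not only its sign, is stable under noise. We prove this by combining a determinant inequality with the recent solution of the Gotsman--Linial conjecture.
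\end{abstract}

\tableofcontents

\section{Introduction}

Random restrictions have long been a basic tool in the study of Boolean functions. One keeps each variable with probability $\beta$, gives the other variables random values, and shows that every function in some class then becomes much simpler. The class considered here consists of the \emph{polynomial threshold functions} (PTFs) of degree $d$. These are the functions $f=\sgn p$ on $\cube^n$, where $p$ is a real polynomial of degree at most $d$ and $\sgn 0=1$. The majority function shows that a restricted PTF need not be constant. The right goal is that it be \emph{$\delta$-close to a constant}, meaning that it takes a single value on all but a $\delta$ fraction of its inputs.

For halfspaces, Chen, Santhanam and Srinivasan \cite{CSS} proved a statement of this kind. They used it to extend the threshold circuit lower bound of Impagliazzo, Paturi and Saks \cite{IPS} to the average case. For higher degrees, Kabanets, Kane and Lu \cite{KKL}, building on work of Kane \cite{Kane}, showed that the restriction fails to be $\delta$-close to a constant with probability at most
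\begin{equation}\label{eq:KKL}
(\sqrt\beta+\delta)\cdot\big(\log(1/\beta)\log(1/\delta)\big)^{O(d^2)}.
\end{equation}
They deduced superlinear wire lower bounds for constant-depth circuits with PTF gates of degree $d\ll\sqrt{\log n/\log\log n}$. For much larger degrees, \eqref{eq:KKL} exceeds $1$ whenever $\beta\ge 1/n$.

A related line of work concerns the \emph{sensitivity} $s_f(x)$, which is the number of coordinates whose flip at $x$ changes $f$. The asymptotic form of the Gotsman--Linial conjecture \cite{GL} asserts that $\E[s_f]=O(d\sqrt n)$ for every degree $d$ PTF. After partial results in \cite{DRST,HKM,Kane}, it was proved in September 2026 by OpenAI \cite{OAI}. A bound on the mean says little about the rest of the distribution of $s_f$. In particular, it gives only $O(\sqrt d\,n^{1/4})$ for the \emph{Boolean surface area} $\E[\sqrt{s_f}]$, whose maximum over halfspaces is $\Theta(\sqrt{\log n})$ \cite{KOS}. Chang, Slote, Tseng, Volberg and Zhang \cite{CSTVZ} used \eqref{eq:KKL} to prove
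\[
\Pr[s_f\ge t]\le\frac{(\log t)^{O(d^2)}}{\sqrt t},
\qquad
\E[\sqrt{s_f}]\le(\log n)^{O(d^2)}.
\]
They also bounded the surface area by $\exp(O(d\sqrt{\log (ed)\log n}))$. They left open the correct dependence on $d$ and the correct power of the logarithm, and remarked that the argument of \cite{OAI} does not seem to apply to the surface area.

Our main result (Theorem~\ref{thm:main}) replaces \eqref{eq:KKL} by $O(d^{13}\sqrt{\beta\log(1/\delta)})$. This determines the worst-case failure probability up to a factor polynomial in $d$. It removes every logarithm from the tail bound above, makes the exponent of $\log n$ in the surface area an absolute constant, and extends the circuit lower bounds to gates of degree $n^{\Omega(1)}$. We do not find the best power of $d$. For the surface area, the best exponent of $\log n$ remains between $1/2$ and $1$.

\subsection{Methods}

The proof of \eqref{eq:KKL} passes through regularity lemmas and the invariance principle, which cost factors exponential in $d$. We use neither. We first prove a weak restriction lemma, with constant failure probability and $\beta=1/\mathrm{poly}(d)$. We then show that any such lemma implies one with the optimal rate.

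\subsubsection{Steep functions, determinants and the stability of values}

By \cite{OAI}, the sign of $p$ rarely changes under noise of rate much less than $1/d^2$. We need to know that $p(x')/p(x)$ is usually close to $1$, where $x'$ is a noisy copy of $x$. This is a different kind of statement: the function $2^{x_1+\dots+x_n}$ has constant sign, but its value changes by a factor of $4$ along every edge.

In Section~\ref{sec:steep} we show that a polynomial of degree $d$ in $10^4d^2$ or more variables cannot grow in this way along nearly all edges. The difficulty is that a few exceptional points may carry values far larger than all the others, so norms of $p$ give no information. We work instead with the space of products $pg$, where $g$ has degree less than half the number of variables. Exceptional points affect only a few dimensions of this space. A dimension count shows that the diagonal of the projection onto the space is nearly constant. A determinant inequality shows that steep growth pushes this diagonal towards the top of the cube.

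The dimension count is in the spirit of Smolensky \cite{Smo} and of \cite{OAI}. We interpret the diagonal probabilistically, as is standard for determinantal measures \cite{Lyons}.

In Section~\ref{sec:stable} we show that if the values of $p$ were unstable, then $p$ would have such steep growth on some subcube. In Section~\ref{sec:weak} we apply this to a vector of partial derivatives of $p$, chosen to be nearly linear after the restriction. This gives the weak restriction lemma.

\subsubsection{Amplification}

We express the failure of a restriction as an event about a point $x$ and a set $I$ of free variables. The event is increasing in $I$, and for each fixed $I$ it is a PTF in $x$. Given the weak lemma, these two properties imply that doubling $\beta$ multiplies the failure probability by at least $3/2$, up to an additive error of order $\sqrt\beta$. Since $3/2>\sqrt2$, the failure probability is itself of order $\sqrt\beta$.

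\subsection{Comparison with the Gaussian setting}

For Gaussian inputs, bounds polynomial in $d$ were already known. Kane \cite{KaneG} showed that the Gaussian surface area of a degree $d$ PTF is at most $d/\sqrt{2\pi}$. O'Donnell, Servedio and Tan \cite{OST}, with an improvement by Kane, and Kelley and Meka \cite{KM} showed that a polynomial is strongly concentrated near a random Gaussian point. The notion of flatness below is a variant of their hyperconcentration.

These arguments use the continuity of Gaussian space. On the cube, a nonzero polynomial of degree $d$ can vanish at all but a $2^{-d}$ fraction of the points, and one flip can change its magnitude by an arbitrary factor.

\paragraph{Organization of this paper:} Section~\ref{sec:main} states the main theorem, reduces it to two technical results, and gives the applications. Sections~\ref{sec:steep}, \ref{sec:stable} and \ref{sec:weak} prove the first technical result, and Section~\ref{sec:amp} proves the second. The circuit lower bound is proved in Section~\ref{sec:circuits}. The last section lists what remains open.

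\section{The Restriction Lemma}\label{sec:main}

We identify a function on a cube with its multilinear expansion $g=\sum_S\widehat g(S)\prod_{i\in S}x_i$, and write $W_j(g)=\sum_{|S|=j}\widehat g(S)^2$. Throughout, $d\ge1$, ``degree $d$'' means degree at most $d$, and $c$ and $C$ denote positive absolute constants.

A \emph{$\beta$-random subset} of a set contains each element independently with probability $\beta$. For $x\in\cube^n$ and $I\subseteq[n]$, let $p_{x,I}$ be the function on $\cube^I$ obtained from $p$ by fixing the variables outside $I$ as in $x$. We write $\Pr_\beta$ for probability over a uniform $x$ and an independent $\beta$-random subset $I$ of $[n]$.

\begin{definition}[Flat polynomials]
A polynomial $g$ is \emph{$L$-flat} if $W_j(g)\le L^{-j}W_0(g)$ for every $j\ge1$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $p:\cube^n\to\R$ have degree $d$, let $f=\sgn p$, and let $\beta\in(0,1]$.
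\begin{enumerate}
\item[(a)] For every $L\ge1$,
\[
{\Pr}_\beta[\,p_{x,I}\text{ is not $L$-flat}\,]\le Cd^{13}\sqrt{\beta L}.
\]
\item[(b)] For every $\delta\in(0,1/2]$,
\[
{\Pr}_\beta[\,f_{x,I}\text{ is not $\delta$-close to a constant}\,]\le Cd^{13}\sqrt{\beta\log(1/\delta)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Let $f$ be majority, let $\delta\le1/16$, and let $n\to\infty$. The restriction is not $\delta$-close to a constant when the fixed variables have a sum of absolute value at most $c\sqrt{\beta n\log(1/\delta)}$. By the central limit theorem, this has probability $\Omega(\min\{1,\sqrt{\beta\log(1/\delta)}\})$. So only the factor $d^{13}$ in (b) can be improved.
\end{remark}

We need one more definition to describe the proof. Let $\partial_Sp$ be the partial derivative of the multilinear polynomial $p$ with respect to the variables in $S$.

\begin{definition}[Disturbing a point]
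Fix $p$ and $R\ge1$, and put
\[
H_R(x,I)=\sum_{\emptyset\ne S\subseteq I}R^{|S|}\big(\partial_Sp(x)\big)^2.
\]
We say that $I$ \emph{$R$-disturbs} $x$ if $H_R(x,I)>p(x)^2$.
\end{definition}

If $I\subseteq J$, then this event is the same for $p$ as for $p_{x,J}$. Theorem~\ref{thm:main} rests on two results. The first is the weak restriction lemma.

\begin{theorem}[Sparse random sets usually do not disturb]\label{thm:weak}
Let $p$ have degree $d$ and let $R\ge1$. If $\beta\le c/(Rd^{23})$, then $\Pr_\beta[I\text{ $R$-disturbs }x]\le1/4$.
\end{theorem}

The second turns a constant bound at one rate into a bound at all rates.

\begin{theorem}[Amplification]\label{thm:amp}
Fix $d$, $R\ge1$ and $\kappa\in(0,1/16]$. Suppose that $\Pr_\kappa[I\text{ $R$-disturbs }x]\le1/4$ for every degree $d$ polynomial in any number of variables. Then for every such polynomial and every $\beta\in(0,1]$,
\[
{\Pr}_\beta[I\text{ $R$-disturbs }x]\le100\,d\sqrt{\beta/\kappa}.
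\]
\end{theorem}

We now connect these results with flatness. If $g$ is not $L$-flat, its \emph{dominant level} is the least $k$ that maximizes $L^kW_k(g)$. Then $k\ge1$, $W_k(g)>0$, and
\begin{equation}\label{eq:dom}
W_j(g)\le L^{k-j}W_k(g)\qquad\text{for all }j\ge0.
\end{equation}
We will also use the identity
\begin{equation}\label{eq:deriv}
\sum_{|S|=a}W_b(\partial_Sg)=\binom{a+b}{b}W_{a+b}(g).
\end{equation}
When $g$ has degree $d$, its right side is at most $d^{\,b}W_{a+b}(g)$.

\begin{lemma}\label{lem:notflat}
Let $g:\cube^I\to\R$ have degree $d$, and let $L\ge17d$. If $g$ is not $L$-flat, then $I$ $(64L)$-disturbs at least half of the points of $\cube^I$.
\end{lemma}
\begin{proof}
Let $k$ be the dominant level, let $w=W_k(g)$, and let $G=(\partial_Sg)_{|S|=k}$. Then $\|\E G\|^2=w$. By \eqref{eq:dom} and \eqref{eq:deriv},
\[
\E\|G-\E G\|^2\le w\sum_{j\ge1}(d/L)^j\le\frac w{16},
\qquad
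\E[g^2]\le2L^kw.
\]
By Markov's inequality, each of the events $\|G\|^2\ge w/4$ and $g^2\le8L^kw$ has probability at least $3/4$. When both hold, $H_{64L}\ge(64L)^kw/4\ge16L^kw>g^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:weak} and \ref{thm:amp} together give
\begin{equation}\label{eq:disturb}
{\Pr}_\beta[I\text{ $R$-disturbs }x]\le Cd^{25/2}\sqrt{\beta R}.
\end{equation}
A polynomial that is not $L$-flat is not $(17dL)$-flat either. Given $I$ and the coordinates of $x$ outside $I$, the remaining coordinates are uniform. So by Lemma~\ref{lem:notflat}, the probability in (a) is at most twice the left side of \eqref{eq:disturb} with $R=64\cdot17dL$. This proves (a).

For (b), put $q=2+\log(1/\delta)$ and $L=10q$. Suppose that $g=p_{x,I}$ is $L$-flat. If $\E g=0$, then $g$ is identically zero and its sign is constant. Otherwise, the hypercontractive inequality \cite[Chapter 9]{OD} gives
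\[
\|g-\E g\|_q^2\le\sum_{j\ge1}(q-1)^jW_j(g)\le(\E g)^2/9.
\]
Hence $\Pr[\,|g-\E g|\ge|\E g|\,]\le3^{-q}\le\delta$, and $\sgn g$ is $\delta$-close to a constant. Now apply (a).
\end{proof}

\subsection{Sensitivity, surface area and circuits}

Here are three consequences.

\begin{corollary}[Tail of the sensitivity]\label{cor:tail}
For every degree $d$ PTF $f$ and every $t\ge1$,
\[
\Pr[s_f(x)\ge t]\le Cd^{13}/\sqrt t.
\]
\end{corollary}
\begin{proof}
Let $f=\sgn p$. If flipping coordinate $i$ at $x$ changes $f$, then $\partial_ip(x)\ne0$ and $2|\partial_ip(x)|\ge|p(x)|$. So every set containing $i$ $5$-disturbs $x$. If $s_f(x)\ge t$, then a $(1/t)$-random set contains such an $i$ with probability at least $1-1/e$. The claim follows from \eqref{eq:disturb}.
\end{proof}

Majority on $2t-1$ variables shows that the dependence on $t$ is optimal.

\begin{corollary}[Boolean surface area]\label{cor:bsa}
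Every degree $d$ PTF $f$ on $\cube^n$ satisfies $\E[\sqrt{s_f}]\le Cd^{13}\log(en)$.
\end{corollary}
\begin{proof}
We have $\E[\sqrt{s_f}]=\sum_{t=1}^n(\sqrt t-\sqrt{t-1})\Pr[s_f\ge t]\le Cd^{13}\sum_{t=1}^n1/t$.
\end{proof}

A \emph{PTF circuit of degree $d$} is a circuit in which each gate computes a degree $d$ PTF of its inputs. There is no bound on the coefficients. The number of wires is the sum of the fan-ins of the gates.

\begin{corollary}[Circuits with gates of polynomially large degree]\label{cor:circuits}
Let $D\ge1$, let $\epsilon=3^{-D}/17$, and let $n$ be sufficiently large in terms of $D$. A PTF circuit on $n$ variables with depth at most $D$, degree at most $n^\epsilon$ and at most $n^{1+\epsilon}$ wires agrees with parity on at most a $\frac12+n^{-\epsilon}$ fraction of the inputs.
\end{corollary}

We prove this in Section~\ref{sec:circuits}.

\section{The Growth of Polynomials along Edges}\label{sec:steep}

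In this section, the points of the $m$-dimensional cube are the subsets of $[m]$, and $N=2^m$. An edge is a pair $x\subset y$ with $|y|=|x|+1$. We call it \emph{steep} for $p$ if $|p(y)|\ge4|p(x)|$.

\begin{theorem}[Low-degree polynomials are not steep]\label{thm:steep}
Let $m\ge10^4d^2$ be odd, and let $p$ be a degree $d$ polynomial with no zero on the $m$-dimensional cube. Then more than $N/400$ edges are not steep for $p$.
\end{theorem}

\subsection{Preliminary lemmas}

The first lemma is the analysis of the edge tester for real-valued functions, due to Chakrabarty and Seshadhri.

\begin{lemma}[\cite{CS}]\label{lem:CS}
Let $\phi$ be a real function on the cube. If exactly $v$ edges $x\subset y$ have $\phi(x)>\phi(y)$, then $\phi$ can be made monotone by changing at most $2v$ of its values.
\end{lemma}

We give the space of functions on the cube the inner product $\sum_xg(x)g'(x)$. For a subspace $F$, let $\ell_F(x)$ be the diagonal entry at $x$ of the orthogonal projection onto $F$. Then $0\le\ell_F\le1$ and $\sum_x\ell_F(x)=\dim F$. Also, $F'\subseteq F$ implies $\ell_{F'}\le\ell_F$.

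Let $V_r$ be the space of functions of degree $r$. It is spanned by the characters $\chi_S(x)=(-1)^{|S\cap x|}$ with $|S|\le r$, so $\ell_{V_r}$ is the constant $\dim V_r/N$. For the rest of the section, $m$ is odd and $r=(m-1)/2$, so that $\dim V_r=N/2$. Put $\psi(x)=|x|-m/2$.

\begin{lemma}\label{lem:det}
Let $q$ be a function with no zeros for which every edge is steep, and let $F=\{qg:g\in V_r\}$. Then $\E_x[\ell_F(x)\psi(x)]\ge\sqrt{m/192}$.
\end{lemma}
\begin{proof}
For a set $B$ of points, write $\psi(B)=\sum_{x\in B}\psi(x)$. Let $U=\{y:|y|>m/2\}$ and $h=\psi(U)$.

Let $A$ be the matrix with a row for each point $x$, a column for each $y\in U$, and entries $\mathbf 1[x\subseteq y]$. Column $y$ is the function $2^{|y|-m}\sum_{S\subseteq[m]\setminus y}\chi_S$. The columns are thus obtained from the characters of degree at most $r$ by a triangular change of basis. So they form a basis of $V_r$, and
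\[
\det(A^{\mathsf T}A)=\prod_{y\in U}N\cdot4^{|y|-m}=4^h.
\]
For a set $B$ of $N/2$ points, let $A_B$ be the square submatrix with rows in $B$. The Cauchy--Binet formula gives $\sum_B\det(A_B)^2=4^h$. The matrix $A_U$ is unitriangular when $U$ is ordered by size, so $\det(A_U)^2=1$.

Choose $B$ at random with probability
\[
\nu(B)=\frac1Z\det(A_B)^2\prod_{x\in B}q(x)^2,
\]
where $Z$ is the normalizing constant. The term $B=U$ shows that $Z\ge\prod_{y\in U}q(y)^2$.

We claim that $\Pr[x\in B]=\ell_F(x)$. Let $a_x$ be $q(x)$ times row $x$ of $A$, written as a column vector, and let $\Gamma=\sum_xa_xa_x^{\mathsf T}$. By Cauchy--Binet again,
\[
\Pr[x\notin B]=\frac{\det(\Gamma-a_xa_x^{\mathsf T})}{\det\Gamma}=1-a_x^{\mathsf T}\Gamma^{-1}a_x=1-\ell_F(x),
\]
which proves the claim.

If $\det A_B\ne0$, then some term in the expansion of this determinant is nonzero. Hence there is a bijection $\pi:B\to U$ with $x\subseteq\pi(x)$ for all $x\in B$. Since every edge is steep, $|q(\pi(x))|\ge4^{|\pi(x)|-|x|}|q(x)|$. Multiplying over $x\in B$ gives
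\[
16^{\,h-\psi(B)}\prod_{x\in B}q(x)^2\le\prod_{y\in U}q(y)^2\le Z.
\]
Therefore $\E[16^{\,h-\psi(B)}]\le\sum_B\det(A_B)^2=4^h$. By Jensen's inequality,
\[
\sum_x\ell_F(x)\psi(x)=\E[\psi(B)]\ge\frac h2=\frac N4\,\E|\psi|.
\]
Finally, $\E[\psi^2]=m/4$ and $\E[\psi^4]\le3(m/4)^2$, so H\"older's inequality gives $\E|\psi|\ge\sqrt{m/12}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:steep}}

\begin{proof}
Suppose that at most $N/400$ edges are not steep. Apply Lemma~\ref{lem:CS} to $\phi(x)=\log(4^{-|x|}|p(x)|)$. This yields a set $X$ of at most $N/200$ points and a function $q$ with no zeros, such that $q=p$ outside $X$ and every edge is steep for $q$. Let
\[
F=\{qg:g\in V_r\},\qquad F_0=\{qg:g\in V_r,\ g=0\text{ on }X\}.
\]
Then $\dim F=N/2$ and $\dim F_0\ge N/2-N/200$. If $g$ vanishes on $X$, then $qg=pg$. Hence $F_0$ lies in $V_{r+d}$ as well as in $F$.

Let $a=\dim V_{r+d}/N$. Every binomial coefficient $\binom mj$ is at most $N/\sqrt m$, so $a\le1/2+1/100$. Since $\ell_{F_0}\le\ell_F$ and $\ell_{F_0}\le a$ at every point,
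\[
\E|\ell_F-a|\le\E[\ell_F-\ell_{F_0}]+\E[a-\ell_{F_0}]\le\frac1{200}+\frac3{200}=\frac1{50}.
\]
We have $\E\psi=0$ and $|\ell_F-a|\le1$. So the Cauchy--Schwarz inequality gives
\[
\E[\ell_F\psi]=\E[(\ell_F-a)\psi]\le\sqrt{\frac1{50}\cdot\frac m4}=\sqrt{m/200}.
\]
This contradicts Lemma~\ref{lem:det}.
\end{proof}

\section{The Stability of Polynomial Values}\label{sec:stable}

We return to the cube $\cube^n$. A \emph{$\gamma$-noisy pair} $(x,x')$ is formed by choosing $x$ uniformly, choosing a $\gamma$-random set of coordinates, and giving these coordinates fresh uniform values to obtain $x'$. The goal of this section is the following theorem. Norms of vectors are Euclidean.

\begin{theorem}[Stability of values]\label{thm:stable}
Let $Q$ be a finite vector of degree $d$ polynomials on $\cube^n$, and let $\epsilon,\eta\in(0,1]$. If $\gamma\le c\,\epsilon^7\eta^8/d^8$, then a $\gamma$-noisy pair satisfies
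\[
\Pr\big[\,\|Q(x')-Q(x)\|>\eta\|Q(x)\|\,\big]\le\epsilon.
\]
\end{theorem}

\subsection{The stability of signs}

We use the solution of the Gotsman--Linial conjecture as a black box.

\begin{theorem}[\cite{OAI}]\label{thm:GL}
Every degree $d$ PTF $f$ on $\cube^n$ satisfies $\E[s_f]\le8d\sqrt n$.
\end{theorem}

This is stated in \cite{OAI} for $d\le n$, and is trivial for $d>n$. We pass between edges and noisy pairs by the block construction of Peres \cite{Peres}, which was applied to PTFs in \cite{DRST,HKM}. Write $z^{\oplus j}$ for $z$ with coordinate $j$ flipped.

\begin{lemma}\label{lem:blocks}
Let $M\ge2$ be an integer and let $\gamma\le2/M$. There is a random map $\Phi:\cube^M\to\cube^n$, each coordinate of which is a constant or a signed variable, with the following property. If $z\in\cube^M$ and $j\in[M]$ are uniform, and $\Phi,z,j$ are independent, then $(\Phi(z),\Phi(z^{\oplus j}))$ is a $\gamma$-noisy pair.
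\end{lemma}
\begin{proof}
Treat the coordinates $i\in[n]$ independently. Choose a uniform sign $a_i$. For each $j$, with probability $\gamma/2$ let $\Phi_i(z)=a_iz_j$. With the remaining probability, let $\Phi_i(z)=a_i$. Then $\Phi(z)$ is uniform. Independently of it, flipping $z_j$ flips a $(\gamma/2)$-random set of coordinates.
\end{proof}

\begin{lemma}\label{lem:NS}
If $f$ is a degree $d$ PTF and $(x,x')$ is a $\gamma$-noisy pair, then $\Pr[f(x)\ne f(x')]\le8d\sqrt\gamma$.
\end{lemma}
\begin{proof}
The probability equals $\frac12\sum_j(1-(1-\gamma)^j)W_j(f)$, which is nondecreasing in $\gamma$. Let $M=\lfloor2/\gamma\rfloor\ge1/\gamma$ and increase the noise rate to $2/M$. Each $f\circ\Phi$ is a degree $d$ PTF on $M$ variables. By Theorem~\ref{thm:GL}, the probability is at most $8d/\sqrt M\le8d\sqrt\gamma$.
\end{proof}

\subsection{The stability of magnitudes}

\begin{lemma}\label{lem:ratio}
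Let $p$ be a degree $d$ polynomial with no zero on $\cube^n$, and let $\epsilon\in(0,1]$. If $\gamma\le c\,\epsilon^7/d^8$, then a $\gamma$-noisy pair satisfies $1/4<|p(x')/p(x)|<4$ with probability at least $1-\epsilon$.
\end{lemma}
\begin{proof}
Put
\[
m=10^4d^2+1,\qquad k=2m/\epsilon,\qquad M=\lceil51200^2\,d^2k^3/\epsilon^4\rceil=O(d^8/\epsilon^7).
\]
By Lemma~\ref{lem:blocks}, it suffices to prove the following for a degree $d$ polynomial $p$ with no zero on $\cube^M$: the fraction $\alpha$ of edges along which $|p|$ changes by a factor of at least $4$ is at most $\epsilon$.

Let $x^{i\to b}$ be $x$ with coordinate $i$ set to $b$. For $b\in\cube$, define $\sigma_i(x)=b$ if $p(x^{i\to b})^2\ge16\,p(x^{i\to-b})^2$. If neither value of $b$ qualifies, let $\sigma_i(x)=0$. Then $\alpha=\Pr_{x,i}[\sigma_i(x)\ne0]$. The function $\sigma_i$ does not depend on $x_i$, and each of the conditions $\sigma_i=1$ and $\sigma_i=-1$ is given by a PTF of degree $2d$.

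Let $x$ be uniform, and let $I$ be a $(k/M)$-random subset of $[M]$. Obtain $y$ from $x$ by giving the coordinates in $I$ fresh values. Put
\[
T=\{i\in I:\sigma_i(x)\ne0\},\qquad K=|\{i\in I:\sigma_i(y)\ne\sigma_i(x)\}|.
\]
Conditioning on $i\in I$ does not change the law of $(\sigma_i(x),\sigma_i(y))$. So Lemma~\ref{lem:NS} gives $\E K\le k\cdot32d\sqrt{k/M}$.

Now fix $x$ and $I$ with $|T|\ge m$, and choose $T'\subseteq T$ of size $m$. Fix also the coordinates of $y$ outside $T'$. Identify the remaining subcube with the subsets of $T'$, by mapping $y$ to $\{i\in T':y_i=\sigma_i(x)\}$. Under this identification, the edge at $y$ in direction $i$ is steep exactly when $\sigma_i(y)=\sigma_i(x)$. By Theorem~\ref{thm:steep}, a uniform point of the subcube lies on more than $1/200$ non-steep edges on average. Thus $\E[K\mid x,I]\ge1/200$ whenever $|T|\ge m$, and so
\[
\Pr[\,|T|\ge m\,]\le200\,\E K\le6400\,dk^{3/2}M^{-1/2}\le\epsilon^2/8.
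\]
Since $\E|I|^2\le2k^2$, the Cauchy--Schwarz inequality gives
\[
\alpha k=\E|T|\le m+\sqrt{\E|I|^2\cdot\Pr[\,|T|\ge m\,]}\le m+\epsilon k/2=\epsilon k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We first show that a single degree $d$ polynomial $p$ satisfies
\begin{equation}\label{eq:scalar}
\Pr\big[\,|p(x')-p(x)|>\eta|p(x)|\,\big]\le\epsilon/2.
\end{equation}
Adding a sufficiently small constant to $p$ preserves each of these finitely many strict inequalities. So we may assume that $p$ has no zeros.

If the event in \eqref{eq:scalar} holds, then either $p$ changes sign or $|p|$ changes by a factor of at least $1+\eta$. The first case has probability at most $8d\sqrt\gamma$, by Lemma~\ref{lem:NS}. In the second case, the absolute value of $p^{\lceil2/\eta\rceil}$ changes by a factor of at least $4$. This polynomial has degree at most $3d/\eta$, so Lemma~\ref{lem:ratio} applies to it. If $c$ is small enough, each case has probability at most $\epsilon/4$, which proves \eqref{eq:scalar}.

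For a vector $Q$, let $\xi$ be an independent standard Gaussian vector and apply \eqref{eq:scalar} to $p=\langle\xi,Q\rangle$. If $\|b\|>\|a\|$, then the Gaussian variables $\langle\xi,b+a\rangle$ and $\langle\xi,b-a\rangle$ have positive covariance. So their product is positive, that is, $|\langle\xi,b\rangle|>|\langle\xi,a\rangle|$, with probability at least $1/2$. Taking $a=\eta Q(x)$ and $b=Q(x')-Q(x)$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:weak}}\label{sec:weak}

Throughout this section, $L=160000\,d^2$ and $\eta=1/(200\sqrt L)$.

\subsection{An unstable vector of derivatives}

If $g$ has dominant level $k$, then its derivatives of order $k-1$ are close to affine functions, and their linear part is not negligible. We show that this makes them unstable.

\begin{lemma}\label{lem:unstable}
Let $g:\cube^J\to\R$ have degree $d$. Suppose that $g$ is not $L$-flat, and let $k$ be its dominant level. Let $J_2$ be a $\frac1{2k}$-random subset of $J$, let $J_1=J\setminus J_2$, and put
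\[
Q=(\partial_Sg)_{S\subseteq J_1,\ |S|=k-1}.
\]
Let $x$ be uniform, and obtain $x'$ by giving the coordinates in $J_2$ fresh values. Then
\[
\Pr\big[\,\|Q(x')-Q(x)\|>\eta\|Q(x)\|\,\big]\ge1/200.
\]
\end{lemma}
\begin{proof}
Let $w=W_k(g)$. For a given choice of $J_2$, write
\[
Q(x)=\E Q+\sum_{i\in J}x_iv_i+P(x),
\]
where $P$ collects the terms of degree at least $2$. By \eqref{eq:dom} and \eqref{eq:deriv},
\[
\E\|P\|^2\le\sum_{j\ge1}d^{\,j+1}L^{-j}w\le\frac w{80000},
\qquad
\E\|Q\|^2\le Lw+kw+\frac w{80000}\le2Lw.
\]
By Markov's inequality, the three bounds
\begin{equation}\label{eq:small}
\|P(x)\|\le\sqrt w/10,\qquad\|P(x')\|\le\sqrt w/10,\qquad\|Q(x)\|\le30\sqrt{Lw}
\end{equation}
all hold, except with probability at most $1/800+1/800+1/400=1/200$.

Next let
\[
Y=\sum_{i\in J_2}\|v_i\|^2=\sum_{|T|=k,\ |T\cap J_2|=1}\widehat g(T)^2.
\]
We have $0\le Y\le w$ and $\E Y=\frac12(1-\frac1{2k})^{k-1}w\ge w/4$. Hence $Y\ge w/8$ with probability at least $1/8$.

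Fix such a $J_2$, and let $\Delta=\sum_{i\in J_2}(x_i'-x_i)v_i$. The variables $x'_i-x_i$ are independent and symmetric, with second moment $2$ and fourth moment $8$. So $\E\|\Delta\|^2=2Y$ and $\E\|\Delta\|^4\le3(2Y)^2$. By the Paley--Zygmund inequality, $\|\Delta\|^2\ge Y$ with probability at least $1/12$.

With probability at least $1/96-1/200\ge1/200$, we therefore have both $\|\Delta\|^2\ge w/8$ and \eqref{eq:small}. In that case
\[
\|Q(x')-Q(x)\|\ge\Big(\frac1{\sqrt8}-\frac15\Big)\sqrt w>0.15\sqrt w\ge\eta\|Q(x)\|.\qedhere
\]
\end{proof}

\subsection{The weak restriction lemma}

\begin{lemma}\label{lem:weakflat}
Let $p$ have degree $d$, let $x$ be uniform, and let $J$ be a $\gamma$-random subset of $[n]$, where $\gamma\le c/d^{23}$. Then $p_{x,J}$ is $L$-flat with probability at least $7/8$.
\end{lemma}
\begin{proof}
Fix $k\in[d]$. Split $J$ into $J_1$ and $J_2$, and define $x'$, as in Lemma~\ref{lem:unstable}. Let $Q=(\partial_Sp)_{S\subseteq J_1,|S|=k-1}$.

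Condition on $J_1$ and on the coordinates of $x$ in $J_1$. Then $Q$ is a fixed vector of degree $d$ polynomials in the other variables. The set $J_2$ is a $\gamma'$-random set of these variables, where
\[
\gamma'=\frac{\gamma/(2k)}{1-\gamma+\gamma/(2k)}\le\gamma.
\]
Apply Theorem~\ref{thm:stable} with $\epsilon=1/(1600d)$. Its hypothesis holds if $c$ is small enough, because $\epsilon^7\eta^8/d^8=\Omega(d^{-23})$. So the event $\|Q(x')-Q(x)\|>\eta\|Q(x)\|$ has probability at most $1/(1600d)$.

Now condition instead on $J$ and on the coordinates of $x$ outside $J$. If $p_{x,J}$ is not $L$-flat and has dominant level $k$, then the same event has conditional probability at least $1/200$, by Lemma~\ref{lem:unstable}. This case thus occurs with probability at most $1/(8d)$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $\gamma=c/d^{23}$ be as in Lemma~\ref{lem:weakflat}. Generate $I$ by choosing a $\gamma$-random set $J$ and then a $\theta$-random subset of $J$, where $\theta=\beta/\gamma\le1/R$.

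Condition on $J$ and on the coordinates of $x$ outside $J$. Suppose that $g=p_{x,J}$ is $L$-flat, and let $w=W_0(g)$. If $w=0$, then $g$ is identically zero and $I$ disturbs no point. Otherwise, since $R\theta\le1$,
\[
\E[H_R(x,I)]\le\sum_{S\ne\emptyset}\E[(\partial_Sg)^2]\le\sum_{j\ge1}2^jW_j(g)\le\frac{4w}L,
\qquad
\Var(g)\le\frac{2w}L.
\]
Hence $H_R(x,I)\le w/4\le p(x)^2$, except with probability at most $16/L+8/L\le1/8$. Adding the probability that $g$ is not $L$-flat gives the bound $1/4$.
\end{proof}

\section{Amplification}\label{sec:amp}

\noindent{\bf Theorem~\ref{thm:amp} (restated)}
{\it Fix $d$, $R\ge1$ and $\kappa\in(0,1/16]$. Suppose that $\Pr_\kappa[I\text{ $R$-disturbs }x]\le1/4$ for every degree $d$ polynomial in any number of variables. Then for every such polynomial and every $\beta\in(0,1]$, we have $\Pr_\beta[I\text{ $R$-disturbs }x]\le100\,d\sqrt{\beta/\kappa}$.}

\begin{proof}
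Fix $p$. Let $u_\beta(x)$ be the probability that a $\beta$-random set $R$-disturbs $x$, and let $\rho(\beta)=\E[u_\beta]$.

Suppose that $\beta\le\kappa$, and abbreviate $u=u_\beta$, $\rho=\rho(\beta)$ and $\gamma=\beta/\kappa$. We first show that
\begin{equation}\label{eq:second}
\E[u^2]\le\rho/2+8d\sqrt\gamma.
\end{equation}
Let $(x,x')$ be a $\gamma$-noisy pair, and let $J$ be the set of coordinates that received fresh values. Let $u^J(y)$ be the probability that a $\kappa$-random subset of $J$ $R$-disturbs $y$. Then
\[
\E[u^2]=\E\big[u(x)\big(u(x)-u(x')\big)\big]+\E\big[u(x)\big(u(x')-u^J(x')\big)\big]+\E\big[u(x)u^J(x')\big].
\]
We bound the three terms in turn.

{\bf The first term.} For each fixed $I$, the points that $I$ does not disturb are those where $p^2-H_R(\cdot,I)\ge0$. This is a PTF condition of degree $2d$. Applying Lemma~\ref{lem:NS} and averaging over $I$ gives $\E|u(x)-u(x')|\le16d\sqrt\gamma$. Since $x$ and $x'$ are both uniform, the first term equals $\frac12\E[(u(x)-u(x'))^2]$, which is at most $8d\sqrt\gamma$.

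{\bf The second term.} If $\gamma=1$, this term is zero, so assume that $\gamma<1$. Let $I$ be a $\kappa$-random subset of $J$, so that $I$ is a $\beta$-random subset of $[n]$. The indicators of $i\in I$ and $i\in J$ have correlation $\lambda$, where
\[
\lambda^2=\kappa\,\frac{1-\gamma}{1-\beta}\le\kappa.
\]
Standardize these indicators to have mean $0$ and variance $1$. Their products over $i\in S$ form orthonormal bases $\phi_S(I)$ and $\phi'_S(J)$, and $\E[\phi_S(I)\mid J]=\lambda^{|S|}\phi'_S(J)$. So every function $h$ satisfies $\Var(\E[h(I)\mid J])\le\kappa\Var(h(I))$.

Take $h(I)$ to be the indicator that $I$ $R$-disturbs a fixed point $y$. We get $\E_J[(u^J(y)-u(y))^2]\le\kappa\,u(y)$. The point $x'$ is uniform and independent of $J$, and $\E[u^2]\le\rho$. By the Cauchy--Schwarz inequality, the second term is at most $\sqrt\rho\cdot\sqrt{\kappa\rho}\le\rho/4$.

{\bf The third term.} Given $x$ and $J$, the point $x'$ is uniform on the subcube where $p_{x,J}$ is defined. The hypothesis, applied to $p_{x,J}$, says that $\E[u^J(x')\mid x,J]\le1/4$. So the third term is at most $\rho/4$. This proves \eqref{eq:second}.

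\medskip
The union of two independent $\beta$-random sets is $(2\beta-\beta^2)$-random. Any superset of a set that disturbs $x$ also disturbs $x$. Hence $u_{2\beta}\ge2u_\beta-u_\beta^2$ at every point. Taking expectations and using \eqref{eq:second}, we obtain
\[
\rho(2\beta)\ge\tfrac32\,\rho(\beta)-8d\sqrt{\beta/\kappa}\qquad\text{for all }\beta\le\kappa.
\]
The desired bound is trivial for $\beta>\kappa$. If $\beta\le\kappa$ and the bound holds for $2\beta$, then
\[
\rho(\beta)\le\tfrac23\,(100\sqrt2+8)\,d\sqrt{\beta/\kappa}\le100\,d\sqrt{\beta/\kappa}.
\]
The theorem follows by induction on the number of doublings that take $\beta$ above $\kappa$.
\end{proof}

\section{Circuits with Polynomial Threshold Gates}\label{sec:circuits}

We now prove Corollary~\ref{cor:circuits}. As in \cite{IPS,CSS,KKL}, we remove one layer of gates at a time by a restriction.

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
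Put $w=n^\epsilon$, $\delta=n^{-3}$ and $a_j=w^{17(3^j-1)}$. Then $a_0=1$, $a_{j+1}=a_j^3w^{34}$ and $n/a_D=w^{17}$.

We reveal a uniform input $x$ in $D$ rounds, numbered $0,\dots,D-1$. Unless an earlier round has failed, round $j$ starts with $m\ge n/a_j$ unrevealed variables and a circuit on them. This circuit has depth at most $D-j$, degree at most $w$, and at most $nw$ wires.

Let $\beta=a_j^{-2}w^{-33}$. Choose a $\beta$-random set $I$ of the $m$ variables, and reveal the others. Call a gate a \emph{bottom gate} if no gate feeds into it. Consider a pair $(G,i)$, where $G$ is a bottom gate and $i$ is one of its variables. Call the pair \emph{bad} if $i\in I$ and, for some value of $x_i$, the function that $G$ computes on $I\setminus\{i\}$ is not $\delta$-close to a constant.

Apply Theorem~\ref{thm:main}(b) to the two PTFs obtained from $G$ by fixing $x_i$. For large $n$, the pair is bad with probability at most
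\[
2\beta\cdot Cw^{13}\sqrt{3\beta\log n}\le\frac{2\beta}{a_jw^3}.
\]
There are at most $nw$ pairs, so the expected number of bad pairs is at most $2\beta m/w^2$.

Reveal every variable that occurs in a bad pair, and let $I^*$ be the set of variables still unrevealed. The choice of $I^*$ does not depend on the values of the variables in $I$, so the variables in $I^*$ remain uniform. We have $\beta m\ge wn/a_{j+1}\ge w^2$. By the inequalities of Chebyshev and Markov,
\[
|I^*|\ge\beta m/2\ge n/a_{j+1},
\]
except with probability at most $24/w^2$. In the exceptional case, we say that the round fails.

A bottom gate with no variable in $I^*$ is now constant. If a bottom gate has a variable $i\in I^*$, then on $\cube^I$ it agrees with a function of $x_i$ alone on all but a $\delta$ fraction of the inputs. Replace each bottom gate by the corresponding constant or literal, and substitute it into the gates above. This lowers the depth and does not increase the degree or the number of wires. It changes the output on $x$ with probability at most $nw\delta$.

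If no round fails, we end with a constant or a literal, and at least two variables are unrevealed. Such a function agrees with parity with probability exactly $1/2$. So the original circuit agrees with parity with probability at most
\[
\frac12+D\Big(\frac{24}{w^2}+nw\delta\Big),
\]
which is at most $\frac12+\frac1w$ for large $n$.
\end{proof}

\section{Concluding Remarks}

We have shown that PTFs of degree $d$ simplify under random restrictions at the same rate as majority, up to a factor polynomial in $d$. Two questions remain.
\begin{enumerate}
\item Can $d^{13}$ be replaced by $d$? We have not optimized the exponent, but our argument cannot reach $1$, because amplification costs a factor of $d$ beyond the loss in Theorem~\ref{thm:weak}. A factor of $d$ is needed in Corollary~\ref{cor:tail}. For $2\le d\le\sqrt t$, the symmetric PTF on $t$ variables that changes sign at the $d$ middle boundaries between levels has sensitivity $t$ with probability $\Omega(d/\sqrt t)$.
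\item Is the Boolean surface area of a degree $d$ PTF at most $O_d(\sqrt{\log n})$, as it is for halfspaces? Corollary~\ref{cor:tail} is optimal for each single $t$. A proof would therefore have to show that one function cannot be extremal at many scales of $t$ at once.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{CS} D.~Chakrabarty and C.~Seshadhri. Optimal bounds for monotonicity and Lipschitz testing over hypercubes and hypergrids. In \emph{STOC}, 2013.

\bibitem{CSTVZ} F.~Chang, J.~Slote, C.-K.~Tseng, A.~Volberg and H.~Zhang. Estimates for the Boolean surface area of polynomial threshold functions. arXiv:2604.08095, 2026.

\bibitem{CSS} R.~Chen, R.~Santhanam and S.~Srinivasan. Average-case lower bounds and satisfiability algorithms for small threshold circuits. In \emph{CCC}, 2016.

\bibitem{DRST} I.~Diakonikolas, P.~Raghavendra, R.~Servedio and L.-Y.~Tan. Average sensitivity and noise sensitivity of polynomial threshold functions. \emph{SIAM J. Comput.} 43, 2014.

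\bibitem{GL} C.~Gotsman and N.~Linial. Spectral properties of threshold functions. \emph{Combinatorica} 14, 1994.

\bibitem{HKM} P.~Harsha, A.~Klivans and R.~Meka. Bounding the sensitivity of polynomial threshold functions. \emph{Theory of Computing} 10, 2014.

\bibitem{IPS} R.~Impagliazzo, R.~Paturi and M.~Saks. Size--depth tradeoffs for threshold circuits. \emph{SIAM J. Comput.} 26, 1997.

\bibitem{KKL} V.~Kabanets, D.~Kane and Z.~Lu. A polynomial restriction lemma with applications. In \emph{STOC}, 2017.

\bibitem{KaneG} D.~Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. \emph{Computational Complexity} 20, 2011.

\bibitem{Kane} D.~Kane. The correct exponent for the Gotsman--Linial conjecture. \emph{Computational Complexity} 23, 2014.

\bibitem{KM} Z.~Kelley and R.~Meka. Random restrictions and PRGs for PTFs in Gaussian space. In \emph{CCC}, 2022.

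\bibitem{KOS} A.~Klivans, R.~O'Donnell and R.~Servedio. Learning geometric concepts via Gaussian surface area. In \emph{FOCS}, 2008.

\bibitem{Lyons} R.~Lyons. Determinantal probability measures. \emph{Publ. Math. IH\'ES} 98, 2003.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OST} R.~O'Donnell, R.~Servedio and L.-Y.~Tan. Fooling Gaussian PTFs via local hyperconcentration. In \emph{STOC}, 2020. Full version with an appendix by D.~Kane.

\bibitem{OAI} OpenAI. Average sensitivity of polynomial threshold functions. Preprint, \texttt{github.com/openai/math}, September 25, 2026.

\bibitem{Peres} Y.~Peres. Noise stability of weighted majority. arXiv:math/0412377, 2004.

\bibitem{Smo} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In \emph{STOC}, 1987.

\end{thebibliography}

\end{document}
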